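# Complete submanifolds with finite total curvature: a Huber–Osserman theorem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that a complete immersed submanifold $M^n$ of $\mathbb R^N$ with $\int|A|^n<\infty$ is proper, has embedded ends, and is diffeomorphic to a closed manifold minus finitely many points. A bound on $\int|A|^n$ alone leaves only finitely many diffeomorphism types. We assume no minimality, no volume growth and no bound on $\nabla A$. We also prove the corresponding structure theorem for hypersurfaces of $\mathbb H^n\times\mathbb R$, where every end is either horizontal or asymptotic to a single vertical hyperplane. This characterizes the minimal hypersurfaces of finite total curvature in $\mathbb H^n\times\mathbb R$ by their ends. The main tool is a smoothing theorem which turns a critical integral bound on $A$ into a pointwise bound for a nearby immersion of the same manifold.

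## 1. Introduction

Throughout, $M$ is a connected $n$-manifold without boundary and $f$ is a smooth immersion of $M$ with complete induced metric. We write $A$, $d$ and $B(x,r)$ for its second fundamental form, intrinsic distance and closed intrinsic balls. For another immersion $h$ we write $A_h$, $d_h$ and $B_h$. The *total curvature* of $f$ is $\int_M|A|^n$.

### Known results

**Euclidean space.** A complete surface of finite total curvature is a closed surface minus finitely many points, by Huber [Hu], and it is proper, by Müller and Šverák [MS]. See Osserman [O] for the minimal case and White [W] for the general one.

For $n\ge3$, Anderson [A1] proved both conclusions for *minimal* submanifolds. Without minimality, properness and finite topology were known under pointwise decay of $A$ [Ri, BJM]. Do Carmo and Elbert [DE] obtained them for hypersurfaces of *finite strong total curvature*, which means
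$$\int_M |A|^q\,d(o,\cdot)^{q-n}+\big|\nabla|A|\big|^q\,d(o,\cdot)^{2q-n}<\infty\quad\text{for some }q>n .$$
From $\int|A|^n<\infty$ alone, it was known that the number of ends and the reduced $L^2$-Betti numbers are finite; see Zhang [Z] and the references there. The bounds in [Z] on ordinary Betti numbers assume that the ends are asymptotically planar graphs.

Finiteness of diffeomorphism types was proved by Ding and Zhang [DZ], following [CKM], for minimal submanifolds with bounded total curvature and bounded volume ratios. Breuning [Br] proved it for closed submanifolds with bounded volume and bounded $\int|A|^p$, where $p>n$.

**Hyperbolic and product spaces.** De Oliveira [Ol] proved properness and finite topology for minimal submanifolds of $\mathbb H^m$ with finite total curvature. Minimal surfaces in $\mathbb H^2\times\mathbb R$ with integrable Gauss curvature are proper, have finite topology, and are asymptotic to ideal polygons [HR, HNST, HMR].

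For minimal hypersurfaces of $\mathbb H^n\times\mathbb R$, $n\ge3$, Bérard and Sa Earp [BS] showed that finite total curvature implies $|A|\to0$ and finite index. Elbert and Nelli [EN] set out to extend Osserman's theorem to this space. They proved properness and finite topology under finite strong total curvature. They also showed that an end approaches a finite union of vertical hyperplanes, assuming that a higher order mean curvature vanishes and that the ideal boundary of the end at finite height lies in that of such a union.

### New results

**Theorem 1.** *Let $n\ge3$ and let $f:M^n\to\mathbb R^N$ be a complete immersion with $\int_M|A|^n<\infty$.*

*(a) The immersion is proper, each end has a neighbourhood on which $f$ is an embedding, and $M$ is diffeomorphic to a closed manifold minus finitely many points.*

*(b) For given $n,N,\Lambda$, the manifolds admitting such an immersion with $\int|A|^n\le\Lambda$, compact or not, fall into finitely many diffeomorphism types.*

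A *vertical hyperplane* is a product $\Pi\times\mathbb R$, with $\Pi\subset\mathbb H^n$ a totally geodesic hyperplane.

**Theorem 2.** *Let $m\ge n\ge2$ and let $f:M^n\to\mathbb H^m\times\mathbb R$ be a complete immersion. Assume that $\int_M|A|^p<\infty$ for some $p\in[n,\infty)$, or that $|A|\to0$ at infinity.*

*(a) The immersion is proper, and $M$ is the interior of a compact manifold with boundary.*

*(b) If $m=n\ge3$, then $M$ is diffeomorphic to a closed manifold minus finitely many points. Each end has an embedded neighbourhood and is of one of two types.*

- *Vertical: there is a single vertical hyperplane $P$ such that $\operatorname{dist}(f,P)\to0$ along the end.*
- *Horizontal: for every $\eta>0$, some neighbourhood of the end is uniformly $\eta$-close to a graph $t=u(x)$ over the exterior of a ball in $\mathbb H^n$, with $|\nabla u|\le\eta$.*

*(c) If $m=n\geq 3$ and $|A|\to0$, each end is itself a graph over the exterior of a ball in $P$ or in $\mathbb H^n$, with $|\nabla u|\to0$.*

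Finite strong total curvature implies $|A|\to0$ [EN, Proposition 4.3]. So Theorem 2 contains the structure theorem of [EN]. For all non-horizontal ends it also gives their asymptotic theorem, with one hyperplane, no curvature equation and no assumption on the ideal boundary.

**Theorem 3.** *A complete minimal hypersurface of $\mathbb H^n\times\mathbb R$, $n\ge3$, has finite total curvature if and only if, outside a compact subset of $M$, it consists of finitely many ends of the following kinds:*

- *(V) a normal graph over the exterior of a ball in a vertical hyperplane, with $|u|+|\nabla u|\to0$;*
- *(H) a graph over the exterior of a ball in $\mathbb H^n$, with $|\nabla u|\to0$ and $\int|\nabla u|^n<\infty$.*

*In case (V), $u$ and its derivatives decay exponentially. If there is only one end, the hypersurface is a vertical hyperplane or an entire graph over $\mathbb H^n$.*

**Sharpness.** Attaching infinitely many rapidly shrinking handles to a totally geodesic hypersurface keeps $\int|A|^p$ finite for $p<n$. In $\mathbb R^N$, rapidly growing handles do the same for $p>n$. So the exponents in Theorems 1 and 2 are optimal. For $n=2$, Enneper's surface has a non-embedded end, and ideal Scherk graphs in $\mathbb H^2\times\mathbb R$ have one end asymptotic to several vertical planes.

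Properness also fails in general Cartan–Hadamard manifolds. Give $\mathbb H^{n-1}\times\mathbb R^2$ the nonpositively curved metric $g_{\mathbb H}+\cosh^2\! r\,g_{\mathbb R^2}$, where $r$ is the distance to a point of $\mathbb H^{n-1}$. If $\gamma$ is a plane curve with curvature $k$, then $\mathbb H^{n-1}\times\gamma$ has total curvature $\int_\gamma|k|^n\cdot\int_{\mathbb H^{n-1}}\cosh^{1-n}r$. This is finite for a non-proper curve that runs through loops of size $2^j$ based at the origin.

## 2. The smoothing theorem

Let $X$ be $\mathbb R^N$ or $\mathbb H^m\times\mathbb R$, and let $p\ge n\geq 2$.

**Theorem 4.** *For each $\eta\in(0,1)$ there are $\delta,\alpha\in(0,1)$, depending only on $\eta,n,p,X$, with the following property. Let $f:M^n\to X$ be a complete immersion. Let $\tau:M\to(0,\infty)$ be $1$-Lipschitz, with $\tau\le1$ if $X\ne\mathbb R^N$, and suppose*
$$\tau(x)^{p-n}\int_{B(x,\tau(x))}|A|^p\le\delta\qquad\text{for all }x\in M. \tag{1}$$
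*Then there is a complete immersion $h:M\to X$ such that*

1. $|A_h|\le\eta/\tau$ *and* $d_X(f,h)\le\eta\alpha\tau$;
2. $d_h(x,y)\le20\,(d(x,y)+\tau(x))$ *for all $x,y$;*
3. $f(x)\ne f(y)$ *whenever* $0<d_h(x,y)\le\alpha\tau(x)$.

We mollify $f$ at increasing scales, in the spirit of Reifenberg [Re] and of Cheeger and Colding [CC2, Appendix 1]. The immersion built at one scale supplies a chart at the next. In that chart we average over the geodesic flow of the *original* metric, as in the segment inequality of [CC1], and find a plane which approximates the chart much better than expected. This gain prevents errors from accumulating. It uses only a lower volume bound, which follows from a degree argument.

We choose constants in the following order: $\lambda\le1/10$, then $\theta$, then $\delta$. Put $\varepsilon=\theta^{3/2}$ and $K=1000$, and assume $K\theta\le1/4$. Constants $C$ depend only on $n,p,X$, and not on $\lambda$. The symbol $o(\varepsilon)$ refers to $\theta\to0$ with $\lambda$ fixed. Such terms are at most $\varepsilon\lambda$ once $\theta$ is small.

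Call an immersion $h:M\to X$ **$s$-good at $x$** if

- (G1) $|A_h|(x)\le\varepsilon/s$;
- (G2) $d_X(h(x),f(x))\le\varepsilon s$;
- (G3) $B_h(x,s)\subset B(x,10s)$ and $B(x,s)\subset B_h(x,10s)$;
- (G4) $f(y)\ne f(x)$ for all $y\in B_h(x,s)\setminus\{x\}$.

Fix a smooth $\phi\ge0$ with $\phi=1$ on $[0,\frac18]$ and $\phi=0$ on $[\frac14,\infty)$. Given $h$ and $s$, let $\mu_x$ be the probability measure on $B_h(x,s)\cap B(x,10s)$ proportional to
$$\phi\big(d_X(h(x),h(y))^2/s^2\big)\,d\mathrm{vol}_h(y).$$
For a Borel set $S\subset M$, define the **$(s,S)$-average** of $h$ by
$$h'(x)=\exp_{h(x)}\big(\chi(x)V(x)\big),\qquad \chi(x)=\mu_x(S),\qquad V(x)=\int\exp_{h(x)}^{-1}h(y)\,d\mu_x(y).$$
Note that $h'(x)=h(x)$ if $d(x,S)>10s$.

**Lemma 5.** *Suppose that $h$ is $\lambda s$-good at every point of $B(x,Ks)$ and that $s^{p-n}\int_{B(x,Ks)}|A|^p\le\delta$. If $X\ne\mathbb R^N$, suppose also that $s\le2\theta$. Then $h'$ is a smooth immersion near $x$, it satisfies (G2)–(G4) at $x$ at scale $s$, and $|A_{h'}|(x)\le C\varepsilon/(\lambda s)$. It also satisfies (G1) at $x$ at scale $s$ if either*

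*(I) $B(x,Ks)\subset S$, or*

*(II) $|A_h|\le\varepsilon^2/s$ on $B(x,Ks)$.*

*Proof.* **Step 1: a chart.** Rescale so that $s=1$. Take normal coordinates at $h(x)$ in which the tangent plane of $h$ is $\mathbb R^n\times0$, and let $\pi$ be the projection onto this plane. On the coordinate ball of radius $100$, the metric is Euclidean up to $O(\theta^2)=o(\varepsilon)$ in every $C^k$ norm. Hence $d_X^2$, $\exp$ and $\exp^{-1}$ agree with their Euclidean versions up to $o(\varepsilon)$ in $C^2$.

By repeated use of (G3), a path from $x$ of $h$-length at most $50$ stays in the compact set $B(x,600)$. There $|A_h|\le\varepsilon/\lambda$, which is small. So a neighbourhood of $x$ inside $B(x,600)$ can be identified with the disc $D_{40}\subset\mathbb R^n$ of radius $40$, in such a way that $x=0$ and
$$h(z)=(z,u(z)),\qquad\|u\|_{C^2}\le C\varepsilon/\lambda,\qquad|f-h|\le2\varepsilon\lambda. \tag{2}$$
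In case (II) we have $\|u\|_{C^2}=o(\varepsilon)$.

The map $\pi\circ f$ is within $2\varepsilon\lambda$ of the identity, and it multiplies $f$-lengths by at most $1+o(\varepsilon)$. Therefore $B(x,1)\subset D_2$, and paths of $f$-length at most $30$ starting in $D_{1/2}$ stay in $D_{40}$. By degree theory, $\pi f(D_{1/2})\supset D_{1/4}$. Hence $\mathrm{vol}_f(D_{1/2})\ge1/C$.

**Step 2: a better plane.** Let $\gamma_v$ be the geodesic of the metric induced by $f$ with unit initial vector $v$. The geodesic flow preserves Liouville measure, so
$$\int_{D_{1/2}}\int_{S_yM}\int_0^{30}|A|^p(\gamma_v(t))\,dt\,dv\,d\mathrm{vol}_f(y)\le C\delta .$$
Choose $y\in D_{1/2}$ at which the inner double integral is at most $C\delta$. By the Hölder and Chebyshev inequalities, the $v\in S_yM$ with $\int_0^{30}|A|(\gamma_v)\,dt>\varepsilon^2$ have measure at most $C\delta\varepsilon^{-2p}$. Fix $\delta$ so small that the remaining vectors are $\varepsilon^2$-dense in $S_yM$.

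The acceleration of $f\circ\gamma_v$ in $X$ is $A(\gamma_v',\gamma_v')$. For each remaining $v$ we therefore have
$$f(\gamma_v(t))=f(y)+t\,df(v)+o(\varepsilon),\qquad 0\le t\le30 .$$
Thus for *every* $w\in T_yM$ with $|w|\le30$ there is $z_w\in D_{40}$ with
$$d(y,z_w)\le|w|,\qquad|h(z_w)-f(y)-df(w)|\le3\varepsilon\lambda. \tag{3}$$
By (2) and (3), the affine plane $f(y)+df(T_yM)$ has slope at most $C\varepsilon/\lambda$. It is the graph of an affine map $\ell$, and
$$|u-\ell|\le C\varepsilon\lambda\quad\text{on }D_{20}. \tag{4}$$

We record two more facts. For $z\in D_2$, choose $w$ with $\pi(f(y)+df(w))=z$. Then $|w|\le3$ and $d_h(z,z_w)\le\lambda$, so (G3) gives $d(z,y)\le10\lambda+3\le4$. Hence
$$B(x,1)\subset D_2\subset B(x,8). \tag{5}$$
Next, if $z\in D_2$ and $f(z)=f(x)$, then $|z|\le4\varepsilon\lambda$ by (2), so $z\in B_h(x,\lambda)$. By (G4) for $h$,
$$f(z)\ne f(x)\quad\text{for }z\in D_2\setminus\{x\}. \tag{6}$$

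**Step 3: the average.** For an ambient point $q=(q',q'')$ with $|q'|\le10$ and $|q''|\le\frac1{10}$, let $\hat\mu_q$ be the probability measure on $D_{20}$ proportional to $\phi(d_X(q,h(\cdot))^2)\,d\mathrm{vol}_h$. Put
$$\hat\chi(q)=\hat\mu_q(S),\qquad\hat V(q)=\int\exp_q^{-1}h\;d\hat\mu_q .$$
For $z\in D_{10}$ we have $\mu_z=\hat\mu_{h(z)}$. Indeed $B_h(z,1)\subset D_{20}$, and the support of $\hat\mu_{h(z)}$ lies in $B_h(z,0.6)$, which lies in $B(z,10)$ by (G3).

Derivatives in $q$ fall only on smooth kernels, and the normalizing integral is bounded below. So $\hat\chi$ and $\hat V$ are smooth, and $\|\hat\chi\|_{C^2}\le C$.

In the definition of $\hat V$, replace $u$ by $\ell$, the ambient metric by the Euclidean one, and $d\mathrm{vol}_h=(1+o(\varepsilon))\,dz$ by $dz$. By (4), this changes $\hat V$ by at most $C\varepsilon\lambda$ in $C^2$. By radial symmetry of the kernel, the new expression is exactly $\Theta(q)-q$, where $\Theta$ is orthogonal projection onto the graph of $\ell$. Hence on $D_{10}$,
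$$h'=h+\chi\,(\Theta h-h)+e,\qquad\|e\|_{C^2}\le C\varepsilon\lambda,\qquad\|\chi\|_{C^2}\le C. \tag{7}$$

The vector $h-\Theta h$ is the component of $(0,u-\ell)$ normal to that plane. Its $C^0$ norm is at most $C\varepsilon\lambda$ and its $C^2$ norm is at most $C\varepsilon/\lambda$. So $h'$ is $C^2$-close to $z\mapsto(z,0)$, with
$$|A_{h'}|\le C\varepsilon/\lambda,\qquad d_X(h',f)\le C\varepsilon\lambda .$$
In particular $B_{h'}(x,1)\subset D_2\subset B_{h'}(x,10)$. Now (5) and (6) give (G3) and (G4).

In case (I), $\chi=1$ and $h'=\Theta h+e$. Since $\Theta h$ parametrizes a plane, $|A_{h'}|\le C\varepsilon\lambda$. In case (II), (4) gives $\|u-\ell\|_{C^2}\le C\varepsilon\lambda$, and (7) again gives $|A_{h'}|\le C\varepsilon\lambda$. Fixing $\lambda$ with $C\lambda\le1$ gives (G2), and also (G1) in both cases. ∎

*Proof of Theorem 4.* Set
$$\sigma(x)=\inf_y\Big(d(x,y)+\min\{\tau(y),\varepsilon^2/|A|(y)\}\Big).$$
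This function is positive and $1$-Lipschitz, with $\sigma\le\tau$ and $\sigma|A|\le\varepsilon^2$. For $k\in\mathbb Z$ put $s_k=\lambda^{-k}$ and
$$S_k=\{\theta\sigma<s_k\le\theta\tau\},\qquad\Omega_k=\{\theta\tau\ge2s_k\},\qquad W_k=\{\theta\tau\ge s_k/2\}.$$

**The iteration.** Assume first that $S_k=\emptyset$ for all $k\le k_0$. Put $f_k=f$ for $k\le k_0$. For $k>k_0$ let $f_k$ be the $(s_k,S_k)$-average of $f_{k-1}$. We claim that $f_k$ is an immersion which is $s_k$-good on $\Omega_k$.

If $k\le k_0$ and $x\in\Omega_k$, then $s_k\le\theta\sigma(x)$, so $|A|\le\varepsilon^2/s_k$ on $B(x,s_k)$. This gives (G1) and (G4), while (G2) and (G3) are trivial.

Assume the claim for $k-1$. If $x\notin W_k$, then $d(x,S_k)\ge2Ks_k$, so
$$f_k=f_{k-1}\quad\text{on }B(x,Ks_k). \tag{8}$$
If $x\in W_k$, then $Ks_k\le\tau(x)$, and $\theta\tau\ge s_k/4\ge2s_{k-1}$ on $B(x,Ks_k)$. So Lemma 5 applies at $x$. Thus $f_k$ is an immersion, and it remains to check (G1) at $x\in\Omega_k$.

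For such $x$ we have $\theta\tau\ge s_k$ on $B(x,Ks_k)$. If (I) fails, then $\theta\sigma\ge s_k$ somewhere in this ball, so $\theta\sigma\ge s_k/4$ on $B(x,2Ks_k)$. The larger ball therefore misses $S_j$ for all $j<k$. Hence $f_{k-1}=f$ on $B(x,Ks_k)$, where $|A|\le4\theta\varepsilon^2/s_k$. So (II) holds, and the claim follows.

Given $x$, let $k$ be the largest index with $x\in W_k$, and put $s(x)=s_k$. Then
$$2\lambda\theta\tau(x)<s(x)\le2\theta\tau(x).$$
By (8), $f_j=f_k$ on $B(x,Ks_k)$ for $j\ge k$. So $h=\lim f_j$ is an immersion, and Lemma 5 gives, for every $x$:
$$|A_h|(x)\le\frac{C\varepsilon}{\lambda s(x)},\quad\text{and (G2)–(G4) hold at $x$ at scale }s(x). \tag{9}$$

**Removing the assumption on $k_0$.** Keep $\sigma$, fix $o\in M$, and replace $\tau$ by
$$\tau_R=\max\{\sigma,\min\{\tau,R-d(o,\cdot)\}\}.$$
The new sets $S_k$ lie in $B(o,R)$, where $\sigma$ is bounded below. They are therefore empty for very negative $k$, and the construction gives an immersion $h_R$.

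At step $j$, the map $f_j$ near a point depends only on the data within distance $Ks_j$. Since $\sum_{j\le k}Ks_j\le2Ks_k$, the map $h_R$ near $x$ depends only on $f,\sigma,\tau_R$ on $B(x,\tau(x))$. On each compact set, $h_R$ is thus independent of $R$ for large $R$. The limit $h$ satisfies (9).

**Conclusion.** Put $\alpha=\lambda\theta$. By (9),
$$|A_h|\le C\lambda^{-2}\theta^{1/2}/\tau,\qquad d_X(f,h)\le(2\varepsilon/\lambda)\,\alpha\tau .$$
This gives property 1 for small $\theta$, and (G4) gives property 3.

Cut a minimizing $f$-geodesic from $x$ to $y$ at successive points $x_i$, so that the piece starting at $x_i$ has length $s(x_i)$, except that the last piece may be shorter. Then (G3) gives $d_h(x,y)\le10\sum s(x_i)\le10(2d(x,y)+\tau(x))$. This is property 2.

Finally, cut any path of finite $h$-length in the same way, using $h$-length. The $i$-th piece lies in $B(x_i,10s(x_i))$, and $\sum s(x_i)<\infty$. So the pieces stay in a compact set. There $s$ is bounded below, so finitely many pieces exhaust the path. Hence the path does not diverge, and $h$ is complete. ∎

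## 3. Euclidean ends

The following lemma is a form of the convexity argument of [A1, BJM].

**Lemma 6.** *Let $n\ge3$. There is a small $\kappa=\kappa(n,N)>0$ with the following property. Let $h:M^n\to\mathbb R^N$ be a complete immersion with $h(o)=0$, and put $\rho=d_h(o,\cdot)$. Suppose $|h||A_h|\le\kappa$ on $\{a\le\rho\le b\}$, where $0<a<b\le\infty$. For $10a/\kappa\le r\le b/10$, put $G(r)=\{\rho\le2r,\ |h|\le r\}$.*

*(i) We have $|h|\ge(1-3\kappa)\rho$ on $\{a/\kappa\le\rho\le b\}$.*

*(ii) $G(r)$ is a compact smooth domain. It contains $B_h(o,r)$ and all minimizing geodesics from $o$ to its points. Increasing $r$ only adds a collar.*

*(iii) Each component $\Sigma$ of $\partial G(r)$ is diffeomorphic to $S^{n-1}$ and has intrinsic diameter at most $4r$. On the component $U$ of $\{\rho\le b,\ r/2\le|h|\le2r\}$ containing $\Sigma$, we have $d_h(x,y)\le C|h(x)-h(y)|$.*

*Proof.* Let $g_h$ be the induced metric. On $\{a\le\rho\le b\}$ we have $\operatorname{Hess}\frac12|h|^2=g_h+\langle h,A_h\rangle\ge(1-\kappa)g_h$. Along a minimizing geodesic from $o$, for $a/\kappa\le\rho\le b$, this gives
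$$\langle h,h'\rangle\ge(1-\kappa)(\rho-a)-a\ge(1-3\kappa)\rho .$$
This proves (i). Since $|h|\le\rho$, it also gives $|h|'\ge1-3\kappa$. Then (ii) follows from the gradient flow of $|h|$.

The second fundamental form of $\Sigma$ in $M$ is at least $(1-\kappa)/r$. By the Gauss equation, $\Sigma$ has sectional curvature at least $(1-C\kappa)/r^2$. As $\dim\Sigma\ge2$, Myers' theorem gives the diameter bound.

So $U$ has intrinsic diameter at most $Cr$, and its tangent planes are within $C\kappa$ of one linear subspace $P$. Since $|\nabla|h||\ge1-3\kappa$, the vector $h/|h|$ is within $C\sqrt\kappa$ of $P$. Let $\pi$ be the projection onto $P$ and put $\Psi(q)=|q|\,\pi q/|\pi q|$. Then $\Psi\circ h$ has almost isometric differential, and $|\Psi\circ h|=|h|$. It is therefore a covering of the annulus $\{r/2\le|q|\le2r\}\subset P$ by $U$. The annulus is simply connected, so this covering is a diffeomorphism. Since $\Psi$ is Lipschitz on $\{|\pi q|\ge|q|/2\}$, (iii) follows. ∎

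*Proof of Theorem 1(a).* Assume $M$ is noncompact and $f(o)=0$. Fix a small $\eta\le\kappa/4$, and take $\delta,\alpha$ from Theorem 4 with $p=n$. Choose $R\ge1$ with $\int_{M\setminus B(o,R)}|A|^n\le\delta$. Choose $\tau_0\in(0,1]$ so that $\int|A|^n\le\delta$ on every ball of radius $\tau_0$. Then
$$\tau=\min\big\{1+|f|,\ \max\{\tau_0,\,d(o,\cdot)-R\}\big\}$$
satisfies (1). Let $h$ be given by Theorem 4.

Outside $B(o,2R)$ we have $\tau\ge1$ and $|f|\le2\tau$. Hence $|h-h(o)|\le4\tau$ and $|h-h(o)||A_h|\le\kappa$ there. Apply Lemma 6 to $h-h(o)$ with $b=\infty$. By (i), $h$ is proper, and so is $f$, because $|h|\le2|f|+1$. By (ii) and (iii), $M$ is the interior of a compact manifold bounded by spheres. Capping these with discs gives the required closed manifold.

Suppose $x,y$ lie far out in the same end and $f(x)=f(y)$. Put $r=|f(x)|$. Then $\tau(x),\tau(y)\in[r/2,2r]$, both points lie in the same set $U$, and $|h(x)-h(y)|\le4\eta\alpha r$. By (iii), $d_h(x,y)\le C\eta\alpha r\le\alpha\tau(x)$ if $\eta$ is small. Property 3 gives $x=y$. ∎

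## 4. Finiteness of diffeomorphism types

We prove Theorem 1(b) by cutting $M$ into necks and pieces of bounded geometry, as in [AC, CKM]. Here "bounded" means bounded in terms of $n,N,\Lambda$. Take $\eta=\kappa/164$ and the corresponding $\delta$, with $p=n$.

**Step 1: boundedly many centres.** We find a function $\tau$ satisfying (1) and points $x_1,\dots,x_J$, with $J\le\max\{1,\Lambda/\delta\}$, such that each $x$ has an index $i$ with
$$\tau_i:=\tau(x_i)\le2\tau(x),\qquad d(x,x_i)\le3\tau(x). \tag{10}$$
If $\int|A|^n\le\delta$, take any $x_1$ and $\tau=1+d(x_1,\cdot)$.

Otherwise let $\tau(x)$ be the largest radius with $\int_{B(x,\tau(x))}|A|^n=\delta$. This function is $1$-Lipschitz and has positive infimum. Choose the $x_i$ successively. Among the points whose ball $B(x,\tau(x))$ misses the balls already chosen, pick one at which $\tau$ is at most twice its infimum over those points. The process stops after at most $\Lambda/\delta$ steps. The first chosen ball that meets $B(x,\tau(x))$ gives (10).

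Let $h$ be given by Theorem 4, and put $\omega=\min_i\big(\tau_i+d_h(\cdot,x_i)\big)$. By (10) and property 2, $\omega\le82\tau$. Hence
$$|A_h|\le\frac{\kappa}{2\omega}. \tag{11}$$
From now on we use only the metric of $h$.

**Step 2: necks.** Put $L=100/\kappa$. Call $r>0$ *free* if none of the numbers $\tau_i$ and $d_h(x_i,x_j)$ lies in $[r/L,Lr]$. For free $r$, the condition $d_h(x_i,x_j)<r/L$ is an equivalence relation on $\{i:\tau_i<r/L\}$. Represent each class by its least index.

Let $i$ be a representative and $\rho_i=d_h(x_i,\cdot)$. Each $x_j$ is closer than $r/L$ to $x_i$ or farther than $Lr$. So $\omega\ge\rho_i/2$ on $\{2r/L\le\rho_i\le Lr/2\}$. By (11), Lemma 6 applies to $h-h(x_i)$ with $a=2r/L$ and $b=Lr/2$. It gives a domain $G_i(r)$.

These domains are disjoint. Their union $M(r)$ is bounded by spheres and satisfies
$$\{\omega\le r/2\}\subset M(r)\subset\{\omega\le3r\}. \tag{12}$$
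The diffeomorphism type of $M(r)$ is constant on each interval of free numbers. For small $r$ it is empty. For large $r$ we may take $b=\infty$, so its interior is diffeomorphic to $M$.

The numbers that are not free form at most $J^2$ compact intervals. The ratio of the endpoints of each lies between $L^2$ and $L^{2J^2}$. Put $Q=2L^{2J^2}$. By induction over these intervals, it suffices to prove the following.

*If $r,r'$ are free, $10\le r'/r\le Q$, and $M(r)$ belongs to a given finite list of diffeomorphism types, then $M(r')$ belongs to a finite list depending only on that list and on $n,N,\Lambda$.*

**Step 3: the piece in between.** Rescale so that $r=1$, and let $W=M(r')\setminus\operatorname{int}M(1)$. By (12), $\partial M(1)$ and $\partial M(r')$ are at distance at least $2$. By (11) and (12), $|A_h|\le2\kappa$ on the $\frac14$-neighbourhood of $W$. So $h$ is a graph of small slope on balls of a fixed radius around the points of $W$. The curvature is bounded there and the injectivity radius is bounded below.

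By Lemma 6(ii), each point of $W$ is joined to some $x_i$ or to $\partial M(1)$ by a path in $W$ of length at most $2Q$. Also, $\partial M(1)$ has boundedly many components, each of diameter at most $4$. Hence $W$ is covered by boundedly many of these graphical balls, and a fixed neighbourhood of $W$ has bounded volume.

Consider any sequence of such pieces $W$. By the local Cheeger–Gromov compactness theorem (see [A2]), these bounds on curvature, injectivity radius and volume give a subsequence whose neighbourhoods converge in $C^{1,\beta}$. Each boundary component is a component of a level set of some $|h-h(x_i)|^2$. Near that component, this function is bounded in $C^2$ and its gradient is bounded below. So the boundaries subconverge in $C^1$, and the pieces are eventually diffeomorphic. Thus $W$ has only finitely many possible diffeomorphism types.

**Step 4: gluing.** The manifold $M(r')$ is obtained by gluing $M(1)$ to $W$ along boundedly many spheres. Suppose a gluing map is changed by an orientation-preserving diffeomorphism of $S^{n-1}$ that extends over the disc. By the disc theorem, that diffeomorphism extends over a collar as the identity near the other boundary component. So the glued manifold is unchanged.

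The quotient $\Gamma_n=\mathrm{Diff}^+(S^{n-1})/\mathrm{Diff}^+(D^n)$ is finite for all $n$, by the theorems of Smale, Cerf and Kervaire–Milnor [Sm, Ce, KM]. So there are finitely many possibilities for $M(r')$. This proves Theorem 1(b). ∎

## 5. Ends in $\mathbb H^m\times\mathbb R$

We prove Theorem 2, assuming as we may that $M$ is noncompact.

### 5.1. Preliminaries

We use two standard facts about a unit speed curve $c$ in $\mathbb H^m$ with curvature at most $k\le1/10$.

**(C1)** If $r$ is the distance to a fixed point, then $(\cosh r)''\ge(1-k)\cosh r>0$ along $c$.

**(C2)** We have $d_{\mathbb H}(c(a),c(b))\ge|b-a|/2$. Every arc of $c$ lies within Hausdorff distance $Ck$ of its chord, and makes an angle at most $Ck$ with the chord at its initial point. The same holds for infinite arcs, which have ideal endpoints.

Fact (C1) follows from $\operatorname{Hess}\cosh r=\cosh r\,g_{\mathbb H}$. For (C2), use polar coordinates about $c(a)$. The angle $\vartheta$ between $c'$ and the radial direction satisfies $\vartheta'\le k-\coth r\,\sin\vartheta$. Hence $\sin\vartheta\le k\min\{1,s-a\}$ at $c(s)$. Now integrate the radial speed $\cos\vartheta$ and the angular speed $\sin\vartheta/\sinh r$.

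For an immersion $h=(F,t)$ into $\mathbb H^m\times\mathbb R$, split $\partial_t=T+\xi$ into tangent and normal parts, so that $T=\nabla t$. If $v$ is a unit tangent vector orthogonal to $T$, the normal part of the ambient curvature vector $\bar R(T,v)v$ is $|T|^2\xi$. By the Codazzi equation, a totally geodesic submanifold of dimension at least $2$ therefore has $T=0$ or $\xi=0$ at each point.

It follows that $\min\{|T|,|\xi|\}(x)$ is as small as we like if $|A_h|$ is small enough on $B_h(x,1)$. Indeed, after applying isometries, local graphs with $\sup|A_h|\to0$ subconverge to a totally geodesic graph.

If $\int|A|^p<\infty$, apply Theorem 4 with $\tau=\min\{1,\max\{\tau_0,d(o,\cdot)-R\}\}$, for $R$ large and $\tau_0$ small. If $|A|\to0$, take $h=f$. In either case, for each small $\eta>0$ we obtain an **$\eta$-approximation**. This is a complete immersion $h$ with $d_X(f,h)\le\eta$, together with a nonempty compact smooth domain $M_0$, such that on each of the finitely many components $E$ of $M\setminus M_0$,
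$$|A_h|\le\eta,\qquad\text{and either }|T|\le\eta\text{ on }E\ \text{ or }\ |\xi|\le\eta\text{ on }E.$$
We call $E$ horizontal in the first case and vertical in the second. Let $r$ be the distance from $F$ to a fixed point of $\mathbb H^m$, and choose $R_0$ with $r,|t|\le R_0$ on $\partial E$. All metric notions below refer to $h$.

### 5.2. Proof of Theorem 2(a)

It suffices to show that $h$ is proper on each $\bar E$, and that $\bar E$ carries a proper nonnegative smooth function with no critical points outside a compact set.

**Horizontal case.** The map $F$ sends geodesics of $E$ to curves of speed close to $1$ and curvature at most $2\eta$. Consider a shortest geodesic from $\partial E$ to $x$. By (C2), $r(x)\ge\frac13d_h(x,\partial E)-R_0$, so $F$ is proper on $\bar E$. By (C1), $\cosh r$ has no critical points where $r>R_0$.

**Vertical case.** Call the components of the level sets of $t$ in $E$ *leaves*. The map $F$ immerses each leaf isometrically in $\mathbb H^m$. The images of leaf geodesics have curvature at most $|A_h|/|T|\le2\eta$. The field $Z=T/|T|^2$ satisfies
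$$Zt=1,\qquad|dF(Z)|\le2\eta,\qquad|Z|\le2,\qquad|\nabla Z|\le C.$$
Let $Y$ be the union of the flow segments of $Z$ in $\bar E$ that meet $\partial E$, so that $\partial E\subset Y$. Each set $Y_s=Y\cap\{t=s\}$ is compact, and
$$r\le2R_0+2\eta|s|,\qquad d_h(\cdot,\partial E)\le2(|s|+R_0)\qquad\text{on }Y_s. \tag{13}$$

We claim that each $x\in E$ is joined to $Y$ by a rectifiable path in $\bar E$ on which $t$ is constant. If not, the leaf $L$ through $x$ is complete and no flow line through $L$ reaches $\partial E$. The flow then defines a local diffeomorphism $\Phi:L\times\mathbb R\to E$. The pulled-back metric dominates $e^{-C|s|}g_L+ds^2$, so it is complete. A local isometry from a complete manifold to the connected manifold $M$ is surjective. But $\Phi$ misses $M_0$. This contradiction proves the claim.

A shortest such path from $Y_{t(x)}$ to $x$ is a leaf geodesic. By (C2) and (13),
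$$d_h(x,\partial E)\le C\big(r(x)+|t(x)|+R_0\big),$$
so $h$ is proper on $\bar E$.

If $r(x)>2R_0+2\eta|t(x)|$, then by (C1) the function $r$ has positive derivative at $x$ along this geodesic. So $x$ is not a critical point of $r^2+t^2$. At the remaining points, if $r^2+t^2$ is large then $|t|>2\eta r$, and so $Z(r^2+t^2)\ne0$. Thus $r^2+t^2$ is the required function. ∎

### 5.3. Proof of Theorem 2(b) and (c)

Now $m=n\ge3$. By part (a), we may enlarge $M_0$ so that each $E$ is a collar neighbourhood of one end of $M$. Fix an end. Choose approximations with $\eta\to0$ along a sequence for which this end always has the same type.

**Horizontal ends.** The map $F$ is a local diffeomorphism and is proper on $\bar E$. Over the exterior of a large ball in $\mathbb H^n$ it is therefore a finite covering. This exterior is simply connected and $\bar E$ has one end, so there is exactly one sheet. Hence a neighbourhood of the end is, under $h$, a graph with $|\nabla u|\le2\eta$.

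**Vertical ends.** The idea is that all levels of the end have the same ideal boundary, while high levels are almost totally geodesic.

*Step 1: there is one leaf at each large height.* Put $t_0=R_0+1$. The leaves at a height $s$ with $|s|\ge t_0$ are complete. They are finite in number, since they all meet $Y_s$. On each of them $\cosh r$ is proper and strictly convex, by (C1) and (C2). So each is diffeomorphic to $\mathbb R^{n-1}$ and has exactly one end, because $n\ge3$.

The flow of $Z$ maps $\{t=t_0\}\setminus Y$ diffeomorphically onto $\{t=-t_0\}\setminus Y$, moving points a bounded distance. It therefore matches the ends of these two level sets. This gives a bijection $L_i^+\leftrightarrow L_i^-$ between their leaves.

For $R$ large, every point of $\bar E$ outside the compact set $\{|t|\le t_0,\ r\le R\}$ receives a label $i$, as follows. A point with $t\ge t_0$ flows down to some $L_i^+$. A point with $t\le-t_0$ flows up to some $L_i^-$. A point with $|t|\le t_0$ flows to both $L_i^+$ and $L_i^-$ for the same $i$. The label is locally constant, and each value is taken on an unbounded set. Since $\bar E$ has one end, there is only one label. Write $L$ for the leaf at height $t_0$.

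*Step 2: its ideal boundary is a round sphere.* Let $\Gamma\subset\partial_\infty\mathbb H^n$ be the ideal boundary of $F(L)$. By Step 1, $\Gamma$ is the set of limit points of $F(x_j)$ over all sequences $x_j$ that diverge in the end with $t(x_j)$ bounded. This description is unchanged if $h$ is replaced by $f$. So $\Gamma$ does not depend on the approximation.

By (C2), $\Gamma$ contains two distinct points $a,b$. Fix a point $q$ on the geodesic joining them. For each approximation, apply (C2) to leaf geodesics in $L$ whose endpoints tend to $a$ and $b$. This gives $y\in L$ with $d_{\mathbb H}(F(y),q)\le C\eta$.

The leaf geodesic rays from $y$ cover $L$. By (C2) again, in the visual sphere at $F(y)$, the set $\Gamma$ is within Hausdorff distance $C\eta$ of the unit sphere of $dF(T_yL)$. Letting $\eta\to0$ shows that $\Gamma=\partial_\infty\Pi$ for a totally geodesic hyperplane $\Pi$ through $q$.

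*Step 3: convergence to $P=\Pi\times\mathbb R$.* Every $x\in E$ with $|t(x)|\ge t_0$ or $r(x)>R_0$ lies on a complete leaf geodesic. This is clear in the first case. In the second, choose an initial vector tangent to the leaf with $dr=0$, which is possible because $n-1\ge2$. By (C1), the geodesic stays in $\{r\ge r(x)\}$, so it never reaches $\partial E$.

Both ideal endpoints of this geodesic lie in $\Gamma$. By (C2), $F(x)$ is within $C\eta$ of $\Pi$. Since $\eta$ is arbitrarily small, $\operatorname{dist}(f,P)\to0$ along the end.

Let $\zeta$ be the signed distance from $h$ to $P$. Outside a compact set, $|\zeta|\le C\eta$ and $|\operatorname{Hess}\zeta|\le C\eta$, hence $|\nabla\zeta|\le C\eta$. So the nearest point projection to $P$ is proper on $\bar E$ and is a local diffeomorphism outside a compact set. Since $P$ is diffeomorphic to $\mathbb R^n$, the covering argument used for horizontal ends applies. A neighbourhood of the end is, under $h$, a normal graph over the exterior of a ball in $P$, with $|u|+|\nabla u|\le C\eta$.

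**Conclusion.** In both cases the end is diffeomorphic to the exterior of a ball in $\mathbb R^n$, so it can be compactified by one point. If $|A|\to0$, then $h=f$ for every $\eta$. This proves (c), and embeddedness in that case.

Otherwise, suppose $f(x)=f(y)$ for points far out in one end. Theorem 4 gives $d_X(h(x),h(y))\le2\eta\alpha$. Since $h$ is a graph of small slope there, $d_h(x,y)\le C\eta\alpha\le\alpha$. Property 3 gives $x=y$. ∎

## 6. Minimal hypersurfaces

*Proof of Theorem 3.* For a complete minimal hypersurface of $\mathbb H^n\times\mathbb R$, finite total curvature implies $|A|\to0$ uniformly at infinity. This is proved in [BS]; if $M$ is not orientable, apply it to the orientable double cover. By Theorem 2(c), there are then finitely many ends, each a graph of type (V) or a graph over the exterior of a ball in $\mathbb H^n$ with $|\nabla u|\to0$. For both directions of the equivalence, it remains to decide when such a minimal graph has finite total curvature near infinity.

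**Ends of type (V).** Let $\zeta$ be the signed distance to $P$ and put $v=\sinh\zeta$. In the ambient space, $\operatorname{Hess}v=v\,g_{\mathbb H}$. By minimality,
$$\Delta_Mv=(n-|T|^2)\,v,\qquad n-|T|^2\ge n-1. \tag{14}$$
Let $\varrho$ be the ambient distance to a fixed point. It is convex, so $\Delta_M\varrho\ge0$. Hence $\psi=e^{-\sqrt{n-1}\,\varrho}$ satisfies $\Delta_M\psi\le(n-1)\psi$. Since $v\to0$, the maximum principle gives $|v|\le C\psi$ on the end, with $C$ depending on the end.

The gradient of $u$ is bounded and $0$ solves the same equation. Interior estimates therefore give the same decay for all derivatives of $u$, and so for $A$. Balls of radius $\varrho$ in $P$ have volume $O(\varrho e^{(n-2)\varrho})$. So $|A|^n$ is always integrable on such an end.

**Graphs over $\mathbb H^n$.** Here $|A|$ is comparable to $|\nabla^2u|$. Interior estimates and the Poincaré inequality give
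$$|\nabla^2u|^n(x)\le C\int_{B_1(x)}|\nabla u|^n ,$$
where $B_1(x)$ is the unit ball in $\mathbb H^n$. Hence $\nabla u\in L^n$ implies $A\in L^n$.

For the converse, use the Ricci identity in $\mathbb H^n$:
$$(n-1)\nabla u=\nabla\Delta u-\operatorname{div}\nabla^2u .$$
Let $\varphi$ have compact support in the exterior domain, with $0\le\varphi\le1$ and $|\nabla\varphi|\le1$. Pair the identity with $\varphi^n|\nabla u|^{n-2}\nabla u$ and integrate by parts:
$$\int(\varphi|\nabla u|)^n\le C\int(\varphi|\nabla u|)^{n-2}|\nabla^2u|^2+C\int(\varphi|\nabla u|)^{n-1}|\nabla^2u| .$$
Young's inequality gives $\int(\varphi|\nabla u|)^n\le C\int|\nabla^2u|^n$. Letting the support of $\varphi$ grow shows that $A\in L^n$ implies $\nabla u\in L^n$ near infinity. This proves the equivalence.

**One end.** If the only end is of type (V), then $v\to0$ on all of $M$. By (14) and the maximum principle, $v\equiv0$. So the hypersurface is $P$.

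Suppose the only end is of type (H). Let $s^*\ge0$ be the largest $s$ such that $f(M)$ meets its vertical translate by $s$. It exists because, for $s>0$, intersections occur only over a fixed ball, and the part of $M$ over that ball is compact.

Translates by $s>s^*$ miss $f(M)$. So at a common point of $f(M)$ and its translate by $s^*$, any two local sheets, one from each, touch from one side. By the maximum principle they coincide. By connectedness and properness, $f(M)$ equals its translate. The end is a graph, so $s^*=0$.

The same argument with $s^*=0$ shows that $f$ is a covering of an embedded hypersurface, and it has one sheet at the end. Thus $F:M\to\mathbb H^n$ is injective and proper. By invariance of domain it is a homeomorphism. For a unit normal $\nu$, the Jacobi field $\langle\nu,\partial_t\rangle$ therefore does not change sign. By the strong maximum principle it has no zeros, so the hypersurface is a smooth entire graph. ∎
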